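# Shortest runs in every vector addition system have linear length

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every vector addition system with states (VASS), in any dimension, there is a constant $C$ such that whenever $q(y)$ is reachable from $p(x)$, it is reachable in at most $C(1+|y-x|)$ steps. The short run can be extracted from any given run by deleting steps. Hence reachability in every fixed VASS is in PSPACE, which matches the known lower bound. Beyond dimension three, the best general upper bound was non-elementary. It also follows that every Petri net language with silent transitions is in NL, and that matrix languages with erasing rules are context-sensitive.

## 1. Introduction

### Previous results

Blondin, Finkel, Göller, Haase and McKenzie [1] proved that reachability in two-dimensional VASS is PSPACE-complete. They flatten a 2-VASS into finitely many linear path schemes. This yields runs whose length is linear in the source and target, with a coefficient depending on the VASS. Flattening fails from dimension three on, where reachability sets need not be semilinear [2].

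When the VASS is part of the input, reachability is Ackermann-complete [3, 4, 5]. In dimension $d\ge3$ it lies in the fast-growing class $\mathsf F_d$ [6]. In dimension three the bound was lowered to 2-EXPSPACE [7], to EXPSPACE [8], and very recently to PSPACE [9, 10]. The last two papers use forms of linear dependence on the endpoints for three counters.

These results do not say how much of the difficulty comes from the system and how much from the configurations. Draghici, Haase and Ryzhikov [11] constructed a *fixed* five-dimensional VASS whose reachability problem is PSPACE-hard. To my knowledge, the best upper bound for an arbitrary fixed VASS of dimension $d\ge4$ was still $\mathsf F_d$. The conjecture that shortest runs in a fixed VASS are linear in the endpoints is, as far as I know, due to Jecker [12]. We prove it in a stronger form.

### New results

Let $A$ be a finite alphabet and $\Delta:A\to\mathbb Z^d$, extended additively to words. A *run* is a pair $(x,w)\in\mathbb N^d\times A^*$ such that $x+\Delta u\ge0$ for every prefix $u$ of $w$. Subwords are scattered subwords. The norm $|\cdot|$ of a vector is the $\ell^1$ norm.

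**Theorem 1.** For all $\Delta:A\to\mathbb Z^d$ and $\Phi:A\to\mathbb Z^e$ there is a constant $C$ with the following property. For every run $(x,w)$ there is a subword $w'$ of $w$ such that $(x,w')$ is a run and
$$\Delta w'=\Delta w,\qquad \Phi w'=\Phi w,\qquad |w'|\le C\,(|\Delta w|+|\Phi w|).$$

The map $\Phi$ represents additional counters that may become negative.

**Corollary 2.** For every VASS there is a constant $C$ with the following property. Given a run from $p(x)$ to $q(y)$ with $m\ge0$ marked steps, some subsequence of its steps contains all the marked ones, is a run from $p(x)$ to $q(y)$, and has length at most $C(1+m+|y-x|)$.

Every run has length $\Omega(|y-x|)$. So in the reachability graph of a VASS, each distance is either infinite or of the same order as the distance between the counter vectors.

**Corollary 3.** Reachability in every fixed VASS is in $\mathrm{NSPACE}(n)\subseteq\mathrm{PSPACE}$ for configurations given in binary, and in NL for configurations given in unary. For the fixed VASS of [11] it is PSPACE-complete.

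**Corollary 4.**

1. In a labelled VASS with silent transitions, accepting by final configuration, every accepted word of length $n$ has an accepting run of length $O(n+1)$. Every such language is therefore in NL.
2. In a matrix grammar with erasing rules and without appearance checking, every generated word of length $n\ge1$ has a derivation of length $O(n^2)$. Every such language is therefore in NP and is context-sensitive.

See [13] for background on erasing in these two models.

The proof does not compute $C$. By [4, 5], $C$ has no primitive recursive bound in the size of the VASS. We claim no improvement for the problem in which the VASS is part of the input.

### Outline

We show that every sufficiently long run can be scaled down by deleting letters, with exact control over the number of deletions of each letter.

Section 3 treats *thin* runs, whose counters are negligible compared with their length. It uses induction on the dimension and the ergodic theorem.

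Section 4 treats all runs. Where some counter is large it can be ignored, as in Rackoff's argument [14], and induction applies. The difficult places are those where all counters are small and start to grow, possibly through unboundedly many rounds. There the result on thin runs lets us build a reserve on all growing counters at proportional cost.

## 2. Preliminaries

**Runs.** Let $\psi(w)\in\mathbb N^A$ be the Parikh vector of $w$. Extend $\Delta$ linearly to $\mathbb R^A$, and fix $B\ge1$ with $|\Delta z|\le B|z|$ for all $z$. Write $\Delta_I$ for the projection of $\Delta$ to a set $I$ of counters.

The configurations of a run $\rho=(x,w)$ are $x_0=x,\dots,x_{|w|}$. Its *height* is $1+\max_t|x_t|$, and its *direction* is $\psi(w)/|w|$. The *reversed run* starts at the target and reads $w$ backwards with effect $-\Delta$.

A vector $q\in\mathbb N^A$ *can be deleted* from $\rho$ if $(x,w')$ is a run for some subword $w'$ with $\psi(w')=\psi(w)-q$. The target then moves by $-\Delta q$.

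**Convexity.** For a real vector $z$, let $E(z)$ be the smallest subspace that contains $z$ and is spanned by rational vectors. A rational linear map $f$ satisfies $f(E(z))=E(f(z))$. A *positive combination* of a finite set has all its coefficients strictly positive. The positive combinations of a set form the relative interior of the cone it generates.

**Lemma 5.** Let $f$ be a bounded measurable map from a finite measure space to $\mathbb R^A$. Let $V$ be the smallest subspace containing almost all its values. For every set $\Omega$ of full measure, $\int f$ is a positive combination of finitely many vectors of $f(\Omega)$ that span $V$.

*Proof.* We may assume $f(\Omega)\subseteq V$. Suppose $\int f$ is not in the relative interior of the cone generated by $f(\Omega)$. Then some nonzero linear form on $V$ is nonnegative on $f(\Omega)$ and nonpositive at $\int f$. It vanishes on almost all values of $f$, contradicting the choice of $V$. Finally, a relative interior point of a cone is a positive combination of a finite spanning set of generators. ∎

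**Nonstandard runs.** We work in an ultrapower by a nonprincipal ultrafilter on $\mathbb N$; see [15]. A nonstandard run is thus represented by a sequence of runs over one standard alphabet. Statements proved for all runs apply to nonstandard runs by transfer.

A number is *limited* if its absolute value is bounded by a standard number. It then has a standard part, written $\operatorname{st}$. We write $a=o(L)$ if $a/L$ is infinitesimal. The direction of a nonstandard word means $\operatorname{st}(\psi(w)/|w|)$. Real parameters such as $\varepsilon,\delta,\lambda$ are always standard.

The times $0,\dots,L-1$ of a nonstandard run of length $L$ carry the uniform Loeb probability measure $\mu$. It is countably additive and is preserved by internal permutations. Let $w_t$ be the letter read at time $t$, and put $\pi_X=\int_X\psi(w_t)\,d\mu(t)$. We use the following fact.

> **(∗)** Suppose the times are cut into an internal family of intervals and $X$ is a measurable union of these intervals. Then $\pi_X$ is the integral over $X$ of the direction of the interval containing $t$.

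This is immediate for internal $X$, and follows in general by approximation from inside.

## 3. Thin runs

A run of length $L$ is *$(\pi,\varepsilon)$-thin* if its height is at most $\varepsilon L$ and $|\psi(w)/L-\pi|\le\varepsilon$. A nonstandard run is *thin* if its height is $o(L)$. The direction $\pi$ of a thin run satisfies $\Delta\pi=0$.

**Theorem 6.** Let $\pi\in\mathbb R^A$ be a probability vector with $\Delta\pi=0$. There are $\varepsilon>0$ and a finite set $\Gamma\subseteq\mathbb N^A\cap E(\pi)$ such that $\pi$ is a positive combination of $\Gamma$, and every $\gamma\in\Gamma$ can be deleted from every $(\pi,\varepsilon)$-thin run.

Note that $\Gamma$ spans $E(\pi)$ and that $\Delta$ vanishes on $\Gamma$.

We use induction on $d$. Until the end of Section 3.3, assume Theorem 6 in all dimensions smaller than $d$. For $d=0$ this assumes nothing.

Let $K(\rho)$ be the real convex cone generated by the standard vectors $\gamma$ that satisfy $\Delta\gamma=0$ and can be deleted from $\rho$. The main step is the following.

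**Proposition 8.** The direction of a thin run $\rho$ of dimension $d$ belongs to $K(\rho)$.

### 3.1 Zooms and plans

Let $t$ be a time and $m$ an unlimited integer, with $|x_t|/m$ limited and $(L-t)/m$ unlimited. The *zoom* at $t$ with scale $m$ is the pair of real functions
$$v(s)=\operatorname{st}\frac{x_{t+\lfloor sm\rfloor}}m,\qquad P(s)=\operatorname{st}\frac{\psi(w_t\cdots w_{t+\lfloor sm\rfloor-1})}m\qquad(s\ge0).$$
They are Lipschitz and satisfy $|P(s)|=s$ and $v=v(0)+\Delta P\ge0$.

Call $s>0$ *regular* if $P'(s)$ exists and $v(s)\ne0$. The set $S(s)=\{i:v_i(s)=0\}$ then has fewer than $d$ elements. Each $v_i$ with $i\in S(s)$ has a minimum at $s$, so $\Delta_{S(s)}P'(s)=0$. Apply Theorem 6 to $\Delta_{S(s)}$ and $P'(s)$, obtaining $\varepsilon$ and a set $\Gamma(s)$.

For all small $\delta>0$, the factor of the run corresponding to $[s,s+\delta]$ is $(P'(s),\varepsilon/2)$-thin on the counters $S(s)$. All other counters are unlimited throughout this factor. The factor stays $(P'(s),\varepsilon)$-thin after any standard number of deletions. Hence:

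> **(∗∗)** Every standard $\mathbb N$-combination of $\Gamma(s)$ can be deleted from this factor, and has effect zero on $S(s)$.

A *plan* is a step function $\lambda\ge0$ with compact support on which $v\ne0$. It is to be read as a rate of deletion. Its *total* is $q=\int\lambda\,dP$, and we put $r(s)=\int_0^s\lambda\,dv$. The plan is *safe* if $\Delta q\le0$ and each counter $i$ has a compact interval $J_i$, possibly empty, such that

* $\lambda v_i=0$ almost everywhere outside $J_i$, and
* $r_i(s)<0$ whenever $s\in J_i$ and $v_i(s)=0$.

**Lemma 9.** The total $q$ of a safe plan is a nonnegative combination of standard vectors $\alpha\in\mathbb N^A\cap E(q)$ that satisfy $\Delta\alpha\le0$ and can be deleted from the run.

*Proof.* Cut the support into short intervals. By Lemma 5, the integral of $\lambda\,dP$ over each interval is a positive combination of vectors $P'(s)$ at regular times $s$ in that interval. We may require $v_i(s)=0$ whenever $s\notin J_i$. This gives regular times $s_1<\dots<s_k$ and vectors $q_j\in\operatorname{cone}\Gamma(s_j)$ with sum $q$. If the intervals are short enough, then
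$$\sum_{j:\,s_j\le s}(\Delta q_j)_i\le0\qquad\text{whenever }v_i(s)=0.\tag{1}$$
Indeed, the sum is $0$ before $J_i$ and equals $(\Delta q)_i$ after $J_i$. Within $J_i$ it approximates $r_i$ uniformly, and $r_i$ is negative on the compact set of zeros of $v_i$ there.

Now let the nonnegative coefficients of the $q_j$ over the sets $\Gamma(s_j)$ vary, subject to (1), $\sum q_j\in E(q)$ and $\Delta\sum q_j\le0$. These are finitely many rational homogeneous constraints. Our solution is therefore a nonnegative combination of integer solutions.

Given an integer solution, delete the $q_j$ from disjoint factors by (∗∗). Counters change by limited amounts, so only positions where a counter $i$ has a limited value need checking. Within the zoom, such a position corresponds to a zero of $v_i$. By (1), the deletions completed earlier have shifted counter $i$ by a nonnegative amount. If the position lies in the $j$-th factor, then $i\in S(s_j)$, and the deletion there remains valid under this shift. After the last factor the shift is $-\Delta\sum q_j\ge0$. ∎

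The next lemma shows how to start a safe plan.

**Lemma 10 (ramp).** Let $a<b$, and let $Z$ be the set of counters for which $v_i$ is not identically zero on $[a,b]$. There are a step function $\lambda:[a,b]\to\{0,1\}$ and times $a_i\in[a,b)$, for $i\in Z$, such that $\lambda v_i=0$ on $[a,a_i)$ and
$$\int_a^s\lambda\,dv_i<v_i(s)\qquad(a_i\le s\le b).$$

*Proof.* Put $\beta(s)=v(s)-\int_a^s\lambda\,dv$. It is constant where $\lambda=1$ and has the increments of $v$ where $\lambda=0$. For each $i\in Z$ fix $e_i\in(a,b)$ with $v_i(e_i)>0$.

We construct $\lambda$ from left to right. At the current time $s$, each $i\in Z$ is of one of two kinds:

* *active*: $a_i$ has been defined and $\beta_i>0$ on $[a_i,s]$;
* *untouched*: $v_i(s)=\beta_i(s)=0$, $s<e_i$, and $\lambda v_i=0$ so far.

At $s=a$, activate the counters that are positive, with $a_i=a$. If all counters of $Z$ are active, finish with $\lambda=1$.

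Otherwise let $\tau\ge s$ be the infimum of the later times at which an untouched counter is positive. Then $\tau<e_i$ for all untouched $i$. Choose $s'>\tau$ at which an untouched counter is positive. Put $\lambda=1$ on $[s,\tau]$ and $\lambda=0$ on $(\tau,s')$. Take $s'$ so close to $\tau$ that the active $\beta_i$ stay positive and $s'<e_i$ for all untouched $i$. Activate the untouched counters that are positive at $s'$, with $a_i=s'$. This step occurs at most $d$ times. ∎

### 3.2 Three kinds of times

Fix a thin run $\rho$ of length $L$ and height $h$, and put $\nu(t)=1+|x_t|$. We disregard the null set of times within a limited multiple of $h$ from either end.

Let $F$ be the set of times $t$ with $\nu(t)$ limited.

Let $D$ be the set of times with *deep dips on both sides*: for every $\delta>0$ there are times $t^-<t<t^+$ such that $(t^+-t^-)/\nu(t)$ is limited and $\nu(t^\pm)<\delta\nu(t)$.

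The sets $F$ and $D$ are measurable and disjoint. Outside $D$, the run has a locally constant scale.

**Lemma 11.** There is an internal partition of the times into intervals $J$, with integers $m_J\ge1$, such that

* $\nu\ge m_J$ on $J$;
* $\sum_Jm_J=o(L)$;
* for almost every $t\notin D$, the ratio $\nu(t)/m_J$ is limited, where $J$ contains $t$.

*Proof.* For a power of two $m$, an *$m$-interval* is a maximal interval on which $\nu\ge m$. Call it *$k$-long* if its length is at least $km$. For $k\le L$, let $m_k(t)$ be the largest $m$ such that $t$ lies in a $k$-long $m$-interval. This is nonincreasing in $k$. Let $f(t)$ be the limit of $\operatorname{st}(m_k(t)/\nu(t))$ over standard $k$.

If $f(t)=0$ then $t\in D$. Indeed, given $\delta<1$, choose a standard $k$ with $2m_k(t)<\delta\nu(t)$. The $2m_k(t)$-interval containing $t$ is not $k$-long, and the two times just outside it serve as $t^\pm$.

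For every standard $k$, the average of $m_k/\nu$ is at least $\int f-1/k$. By overspill this holds for some unlimited $k\le L$, which we fix. Since $\operatorname{st}(m_k/\nu)\le f$, equality holds almost everywhere. Take the maximal intervals $J$ on which $m_k$ is constant, and let $m_J$ be its value on $J$. The first and third properties follow.

Let $N_m$ be the number of $k$-long $m$-intervals. At most $N_m+N_{2m}$ intervals $J$ have $m_J=m$. For $m\le m_k(t)$, the $m$-interval $I_m(t)$ containing $t$ has length at least $k\,m_k(t)$. Thus
$$\sum_m mN_m=\sum_t\sum_{m\le m_k(t)}\frac m{|I_m(t)|}\le\frac{2L}k .$$
Hence $\sum_J m_J\le3L/k=o(L)$. ∎

Let $T$ be the set of times for which $m_J$ is unlimited and $\nu(t)/m_J$ is limited. For almost every time, the distance to the ends of its interval $J$ is an unlimited multiple of $m_J$. So $T\cap D$ is null, and $F,T,D$ partition the times up to a null set. The direction of $\rho$ is $\pi_F+\pi_T+\pi_D$.

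**Lemma 12.** $\pi_F\in K(\rho)$ and $\pi_T\in K(\rho)$.

*Proof for $F$.* Enumerate the standard configurations. Let $F_c$ consist of the times $t$ for which $c$ is the first configuration in the enumeration that is visited at limited distance from $t$. These sets partition $F$.

By Poincaré recurrence for $t\mapsto t+1 \bmod L$, almost every time in $F_c$ lies between two consecutive visits to $c$ at limited distance from each other. The factor between these visits has effect zero and can be deleted. Now apply (∗) and Lemma 5.

*Proof for $T$.* Cut each $J$ into blocks of length $m_J$, and disregard the remainders, which form a null set. Associate with $t\in T$ the zoom at the start of its block, with scale $m_J$.

Rotating every $J$ cyclically by $m_J$ preserves $\mu$. Almost everywhere, it preserves $T$ and shifts the zoom by one unit. Apply Birkhoff's ergodic theorem [16] to $P(1)$ and to the indicators of a countable base of the space of zooms, with the topology of locally uniform convergence. For almost every $t\in T$ we obtain:

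* $P(k)/k$ converges to a vector $u=u(t)$.
* For all $M,\varepsilon>0$, the *returns* have positive lower density. A return is an integer $k$ such that $(v(k+\cdot),\,P(k+\cdot)-P(k))$ is $\varepsilon$-close to $(v,P)$ on $[0,M]$.

Moreover $\int_Tu\,d\mu=\pi_T$ by (∗). By Lemma 5, it suffices to show $u\in K(\rho)$ for each such zoom. We have $|v|\ge1$, and recurrence gives $\Delta u=0$. By Lemma 9 it suffices to find a safe plan with total $ku$ for some $k>0$.

Let $V$ be the span of the increments of $P$, and let $Z$ be the set of counters with $v_i\not\equiv0$. By recurrence, choose $0<M_1<M_2<M$ such that

* each counter of $Z$ is positive somewhere in each of $(0,M_1)$, $(M_1,M_2)$ and $(M_2,M)$;
* the increments of $P$ within $[0,M]$ span $V$.

Choose $s_1,\dots,s_n\in(M_1,M_2)$ such that $\sum_jv(s_j)$ is positive on $Z$. Below, the constants in $O(\cdot)$ do not depend on $\varepsilon$ or $k$.

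For small $\varepsilon$, a fixed basis of $V$ consisting of increments within $[0,M]$ remains a basis, with uniformly bounded inverse, when shifted to a return $k'$. Hence every $e\in V$ equals $\int\sigma\,dP$ for a signed step function $\sigma$ on $[k',k'+M]$ with $|\sigma|=O(|e|)$. Call $\sigma$ a *correction by $e$*.

Let $k$ be a large return. Let $\lambda_0$ be the ramp on $[0,M_1]$, equal to $1$ on $[M_1,k+M_2]$, and the time-reversed ramp on $[k+M_2,k+M]$. For small $\varepsilon$, both ramps involve all of $Z$. Put
$$\lambda_1=\varepsilon\lambda_0+\frac{1-\varepsilon}n\sum_j\mathbf 1_{[s_j,\,k+s_j]}.$$
On $[M,k]$ we have $\lambda_1=1$ and $r_i\le v_i-c$ for all $i\in Z$, where $c>0$ is independent of $k$ and of small $\varepsilon$. The total of $\lambda_1$ is $P(k)+O(1)$. Its effect is $O(\varepsilon)$, because $k$ is a return.

The interval $[M,k]$ contains at least $c_\varepsilon k$ disjoint intervals $[k',k'+M]$ with $k'$ a return, for some $c_\varepsilon>0$. In one of them, make a correction of size $O(\varepsilon)$ that brings the effect of the total to zero. The total is now $ku-e$, where $e\in V$, $\Delta e=0$, and $|e|/k\to0$ as $k\to\infty$.

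Distribute $e$ equally as corrections over the other intervals. Each has effect zero, so their changes to $r$ do not accumulate. Take $\varepsilon$ small and then $k$ large. The resulting function $\lambda$ is nonnegative, has total $ku$, and satisfies $r_i<v_i$ on $[M,k]$ for $i\in Z$.

On $[0,M]$, consider a zero of $v_i$ after the time $a_i$ of the first ramp. The ramp contributes a negative amount to $r_i$ there, and each indicator contributes a nonpositive amount. Before $a_i$ we have $\lambda v_i=0$. Since $r(s)=-\int_s^\infty\lambda\,dv$, the argument on $[k,k+M]$ is symmetric. So $\lambda$ is safe. ∎

The times in $D$ need a different treatment. A *kit* of $\rho$ consists of a set $Z$ of counters and finite standard sets $\Gamma,U^+,U^-\subseteq\mathbb N^A$ such that:

1. For $\gamma\in\Gamma$, the effect $\Delta\gamma$ is supported in $Z$, and $\gamma$ can be deleted from $\rho$ when the counters in $Z$ are ignored.
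2. Each $\alpha\in U^+$ has $\Delta\alpha\le0$ and can be deleted from $\rho$. Each $\alpha\in U^-$ has $\Delta\alpha\ge0$ and can be deleted from the reversed run.
3. $U^+\cup U^-\subseteq\operatorname{span}\Gamma$, and both $\sum_{U^+}\Delta\alpha$ and $\sum_{U^-}\Delta\alpha$ have support exactly $Z$.

Thus deleting an element of $U^+$ creates a surplus, and deleting an element of $U^-$ absorbs one.

**Lemma 13.** $\pi_D$ is a positive combination of the set $\Gamma$ of some kit of $\rho$.

*Proof.* If $D$ is null, take all the sets empty. Otherwise cut the run into consecutive *tiles*, where the tile starting at $t$ has length $\lceil\nu(t)/4B\rceil$. The set $D$ is a union of tiles. A neighbour of a tile in $D$ is again in $D$, and their lengths differ by a factor of at most two. So passing to neighbours preserves null sets.

For each tile in $D$, take the zoom at its start, with its length as scale. By (∗), $\pi_D$ is the integral of $P'(s)$ over $D\times[0,1]$. Let $V$ be the smallest subspace containing almost all these derivatives. Let $Z$ be the set of counters $i$ with $v_i(s)>0$ on a subset of $D\times[0,1]$ of positive measure.

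Call a tile *typical* if, on $[0,1]$, its $P$ takes values in $V$ and its $v$ is supported in $Z$. Almost every tile of $D$ is typical, together with all tiles a standard number of tiles away from it.

By Lemma 5, $\pi_D$ is a positive combination of finitely many derivatives that span $V$, taken at regular times $s$ of typical tiles. Let $\Gamma$ be the union of the corresponding sets $\Gamma(s)$. Then $\pi_D$ is a positive combination of $\Gamma$, we have $V\subseteq\operatorname{span}\Gamma$, and (∗∗) gives condition 1.

For $i\in Z$, choose a tile on which $v_i\not\equiv0$ and which is typical together with all tiles a standard number of tiles away. Let $s^*\le\infty$ be the first zero of $v$ in its zoom. Each compact part of $[0,s^*)$ is covered by finitely many tiles, so $P$ takes values in $V$ there. By the definition of $D$, the infimum of $|v|$ on $[0,s^*)$ is zero.

Choose $b<s^*$ so large that every counter that is positive somewhere in $[0,s^*)$ is positive somewhere in $[0,b]$. Use the ramp on $[0,b]$, and continue with $\lambda=1$ up to a time $b'<s^*$ at which $|v(b')|$ is sufficiently small. The total $q\in V$ has effect $v(b')-\beta(b)$, with $\beta$ as in Lemma 10. This is negative on all those counters, including $i$, and zero on the others. The plan is safe.

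Lemma 9 gives a deletable $\alpha\in E(q)\subseteq\operatorname{span}\Gamma$ with $\Delta\alpha\le0$ and $(\Delta\alpha)_i<0$. These vectors, for $i\in Z$, form $U^+$. The same argument backwards in time gives $U^-$. ∎

### 3.3 Completing the induction

Cut any run of length $L$ and height $h\le L$ into $N=\lfloor\sqrt{L/h}\rfloor$ *cells* whose lengths differ by at most one. If the run is thin, then $N$ is unlimited and every cell is thin.

*Proof of Proposition 8.* Suppose $(Z,\Gamma,U^+,U^-)$ is a kit of infinitely many cells. We claim that every positive combination $q$ of $\Gamma$ with $\Delta q=0$ lies in $K(\rho)$. The argument adapts the pumping construction of Kosaraju [17] to deletions.

It suffices to treat rational coefficients. Put $a^\pm=\sum_{\alpha\in U^\pm}\alpha$. Choose positive integers $M,M'$ such that $b=Mq-M'(a^++a^-)$ is an $\mathbb N$-combination of $\Gamma$. Working from left to right, with a new cell for every deletion, delete

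* all elements of $U^+$, $kM'$ times;
* then the terms of $b$, $k$ times;
* then all elements of $U^-$, $kM'$ times.

After $j$ copies of $b$, the counters are shifted by
$$M'\bigl((k-j)(-\Delta a^+)+j\,\Delta a^-\bigr).$$
This is at least $k$ on $Z$ and zero elsewhere. Within one copy of $b$, the shift varies by an amount independent of $k$. So the middle phase is valid for large standard $k$. The first and last phases are valid by condition 2. In total we have deleted $kMq$, which proves the claim.

There are only countably many possible kits. So, apart from countably many cells, every kit of a cell is a kit of infinitely many cells. Apply Lemmas 12 and 13 to a non-exceptional cell. Its vector $\pi_D$ has effect zero, because its direction, $\pi_F$ and $\pi_T$ do. By the claim, the direction of the cell lies in $K(\rho)$. Now (∗) and Lemma 5 finish the proof. ∎

*Proof of Theorem 6.* Let $G_n(\rho)$ be the set of $\gamma$ with $|\gamma|\le n$ and $\Delta\gamma=0$ that can be deleted from at least $N/n$ cells. It increases with $n$.

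Let $\rho$ be thin with direction $\pi$. For each standard $\gamma$, discard the cells from which it can be deleted if they form a null set. Apply Proposition 8 to the remaining cells, and then Lemma 5. This gives $\pi\in\operatorname{cone}G_n(\rho)$ for some standard $n$.

Consequently there is one standard $n$ such that $\pi\in\operatorname{cone}G_n(\rho)$ for all $(\pi,1/n)$-thin runs. Otherwise transfer would give a counterexample with $n$ unlimited, contradicting the previous paragraph.

There are finitely many sets $G\subseteq\mathbb N^A$ of vectors of norm at most $n$ with $\pi\in\operatorname{cone}G$. Intersect all their cones with $E(\pi)\cap\mathbb R_{\ge0}^A$. The result is a rational polyhedral cone containing $\pi$. Choose a finite set $\Gamma$ of integer vectors in it of which $\pi$ is a positive combination. Scale them so that each is an $\mathbb N$-combination of each such $G$.

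For small $\varepsilon$, the number $N/n$ exceeds the number of terms in all these combinations. Given $\gamma\in\Gamma$, expand it over $G_n(\rho)$ and delete the terms in distinct cells. ∎

Theorem 6 now holds in every dimension, so we may add counters freely.

**Corollary 7.** In Theorem 6, we may require that every $\mathbb N$-combination $q$ of $\Gamma$ with $|q|\le\varepsilon L$ can be deleted, and that no counter of the resulting run exceeds the original height $h$.

*Proof.* Give each counter a complementary counter, so that their sum is $h$. Deletions then leave the height of the enlarged run unchanged. Apply Theorem 6 to $(\Delta,-\Delta)$, obtaining $\varepsilon_0$ and $\Gamma$. For sufficiently small $\varepsilon$, the enlarged run remains $(\pi,\varepsilon_0)$-thin while we delete the terms of $q$ one by one. ∎

## 4. Scaling arbitrary runs

### 4.1 Removable pairs

Fix an unlimited integer $L$. A nonstandard integer vector is *divisible* if every standard positive integer divides it. A *representative* of a real vector $z$ is a divisible vector $z^*$ in the nonstandard extension of $E(z)$ with $\operatorname{st}(z^*/L)=z$. Thus $z^*$ satisfies exactly every homogeneous rational linear equation satisfied by $z$.

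**Lemma 14.**

1. Every $z$ has a representative. If $z\ge0$, then $z^*\ge0$.
2. Rational linear maps send representatives to representatives.
3. Every representative of $z$ extends to a representative of $(z,z')$.
4. Let $z$ be a positive combination of a finite set $\Gamma$ of integer vectors. Every divisible vector $y$ in the extension of $\operatorname{span}\Gamma$ with $\operatorname{st}(y/L)=z$ is a combination of $\Gamma$ with nonnegative nonstandard integer coefficients.

*Proof.* For 1, expand $Lz$ in an integer basis of $E(z)$. Round the coefficients to multiples of $n!$, where $n$ is unlimited and $n!=o(L)$. In any representative, zero coordinates stay zero and positive ones stay positive. Part 2 is immediate.

For 3, take any representative of $(z,z')$. Its first component differs from the given representative by a divisible vector of size $o(L)$. Correct this using a rational linear section of the projection $E(z,z')\to E(z)$. For 4, take a representative of the positive coefficient vector and correct it in the same way. ∎

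A pair $(r,q)\in\mathbb R^d\times\mathbb R^A$ is *removable* from a run $(x,w)$ if, for **every** representative $(r^*,q^*)$, there is a subword $w'$ such that $\psi(w')=\psi(w)-q^*$ and $(x-r^*,w')$ is a run. Parts 1–3 of Lemma 14 give two rules.

* **Concatenation.** If $(r,q)$ and $(r+\Delta q,q')$ are removable from two consecutive factors, then $(r,q+q')$ is removable from their concatenation.
* **Monotonicity.** If $(r,q)$ is removable and $r'\le r$, then $(r',q)$ is removable.

For the first rule, extend the given representative to one of $(r,q,q')$. For the second, extend it to one of $(r,r',q)$.

**Theorem 15.** Let $(x,w)$ be a run for which $\xi=\operatorname{st}(x/L)$ and $p=\operatorname{st}(\psi(w)/L)\ne0$ exist. Then $\lambda(\xi,p)$ is removable for every $0<\lambda<1$.

We again use induction on $d$. Fix $\lambda$, and let $(v,P)$ be the zoom of the run at its start, with scale $L$, defined on $[0,|p|]$. For each real time fix a corresponding position of the run, using the two ends of the run for $0$ and $|p|$. An interval $[s,t]$ then denotes a factor. Call it *good* if $\lambda\,(v(s),P(t)-P(s))$ is removable from it. A union of two consecutive good intervals is good.

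**(Z)** *If $v=0$ on $[s,t]$, then $[s,t]$ is good.*

The factor is thin. Divide a representative of $\lambda(P(t)-P(s))$ into a large standard number of equal parts. Delete them one after another, using Lemma 14(4) and Corollary 7. All intermediate runs are thin and have the same direction. This also settles the case $d=0$.

**(P)** *Let $0<g<1$ and $o\ge0$. If $gv+o$ is nowhere zero on $[s,t]$, then*
$$\bigl((1-g)v(s)-o,\ (1-g)(P(t)-P(s))\bigr)$$
*is removable from $[s,t]$.*

By compactness and concatenation, we may assume the interval is so short that $gv_i(s)+o_i>B(t-s)$ for some counter $i$. This counter stays nonnegative along every subword. Apply the induction hypothesis and monotonicity to the other counters.

In particular, an interval on which $v$ has no zero is good. The remaining case is the following.

**Lemma 16.** If $v(s)=0$, then $[s,b]$ is good for all $b>s$ that are sufficiently close to $s$ and satisfy $v(b)\ne0$.

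Reversing the run gives the same statement to the left of $s$.

*Proof of Theorem 15 from Lemma 16.* We claim that, for every $s$, the interval $[s,t]$ is good for all $t>s$ sufficiently close to $s$. The only case not yet covered is $v(s)=v(t)=0$ with $v\not\equiv0$ on $[s,t]$.

Let $t'=\sup\{\tau<t:v(\tau)\ne0\}$. By the reversed lemma, there is $\tau\in(s,t')$ with $v(\tau)\neq0$ and $[\tau,t']$ good. The interval $[s,\tau]$ is good by Lemma 16. If $t'<t$, then $[t',t]$ is good by (Z). This proves the claim.

The symmetric claim holds to the left of each point. By compactness (Cousin's lemma), $[0,|p|]$ is a finite union of consecutive good intervals. ∎

### 4.2 Proof of Lemma 16

Shift time so that $s=0$ and $P(0)=0$. Then $v=\Delta P$. Choose $\eta>0$ so small that:

* every counter is either identically zero on $[0,\eta]$ or positive at arbitrarily small times;
* the smallest rational subspace $E$ containing $P([0,t])$ is the same for all $t\in(0,\eta]$.

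Call the two sets of counters $Y$ and $Z$, respectively. We may assume $Z\ne\emptyset$. Let $\Theta$ be an integer matrix with kernel $E$. Since $\Delta_Y$ vanishes on $E$, it factors through $\Theta$.

#### Step 1: a convex family of subwords

Choose an integer $h\ge1$ with $h=o(L)$ that bounds, throughout $[0,\eta]$, the counters in $Y$ and the absolute values of the coordinates of $\Theta$ on prefixes. Cut this factor into cells of length $H=\lceil\sqrt{hL}\rceil$, the last possibly shorter. Their number $N$ satisfies $hN=o(L)$, and $H=o(L)$.

Call a subword *admissible* if

* the counters in $Y$, started at their original values, stay nonnegative;
* the coordinates of $\Theta$ on its prefixes stay in $[-h,h]$;
* the Parikh vector deleted from each cell lies in $\ker\Theta$.

The counters in $Z$ are ignored here. At cell boundaries, both $\Theta$ and the counters in $Y$ have their original values. So admissibility is a separate condition on each cell. The counters in $Y$ stay $O(h)$ along every admissible subword.

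The *path* of an admissible subword is the function $Q:[0,\eta]\to E$, where $Q(t)$ is the standard part of $1/L$ times the Parikh vector of the letters kept up to time $t$. Paths are continuous and nondecreasing. Let $\mathcal P$ be the set of paths. It contains $P$ and has two further properties.

First, $0\in\mathcal P$. Take a shortest admissible subword of each cell. If its length were an unlimited multiple of $h$, it would be a thin run for the counters $Y$ and $h\pm\Theta_j$, and Theorem 6 would shorten it. So the total length is $O(hN)=o(L)$.

Second, let $Q_0,Q_1\in\mathcal P$ and let $g$ be a step function with values in $[0,1]$. Then
$$t\mapsto\int_0^t g\,dQ_1+\int_0^t(1-g)\,dQ_0$$
belongs to $\mathcal P$. To see this, choose between the two subwords independently in each cell, with probability given by $g$. The variances sum to $O(NH^2)=o(L^2)$. By Kolmogorov's inequality, some choice has all its prefix sums within $o(L)$ of their expectations.

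Thus $\mathcal P$ is convex. The cone $\mathcal C=\mathbb R_{\ge0}\mathcal P$ is closed under sums and under multiplication of increments by nonnegative step functions. In particular, a path can be stopped at any time.

#### Step 2: what can be produced arbitrarily early

Call $Q\in\mathcal C$ *anchored* if $Q=cP$ on $[0,\delta]$ for some $c\ge0$ and $\delta>0$. For $I\subseteq Z$ define
$$O_I(t)=\{Q(t):Q\text{ anchored},\ \Delta_IQ\ge0\text{ on }[0,t]\},\qquad O_I=\bigcap_{t>0}\overline{O_I(t)}.$$
These are convex cones of nonnegative vectors in $E$, and $O_I(t)$ increases with $t$.

**Claim A.** *If $\Delta_I$ vanishes on $O_I$, then $O_I(t)\subseteq O_I$ for all small $t$.*

*Proof.* Let $\theta(t)$ be the supremum of $\operatorname{dist}(u,O_I)$ over the unit vectors $u\in O_I(t)$. By compactness, $\theta(t)\to0$ as $t\to0$. Suppose $\theta(t)>0$ for all $t$.

Choose $t_k\to0$ and unit vectors $u_k\in O_I(t_k)$ with
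$$\operatorname{dist}(u_k,O_I)\ge(1-1/k)\,\theta(t_k).$$
We may assume $u_k\to u\in O_I$. Let $Q_k$ be a path witnessing $u_k\in O_I(t_k)$, stopped at $t_k$. Every value of $Q_k$ lies in $O_I(t_k)$ and has norm at most one. Hence $|\Delta_IQ_k|\le B\theta(t_k)$ throughout.

Take $a_k>0$ and an admissible subword with path $a_kQ_k$. Turn it into an auxiliary run as follows.

* Its counters are $Y$, the quantities $h\pm\Theta_j$, and $I$. The counters in $I$ start at values $o(L)$ large enough to keep them nonnegative.
* Replace the letters in $[0,\delta_k]$ by fresh copies, where $\delta_k>0$ is chosen with $|Q_k(\delta_k)|\le1/k$.
* At every cell boundary insert fresh letters that decrease each counter $h\pm\Theta_j$ to zero by unit steps and then restore it. This adds $O(hN)=o(L)$ letters.

Suppose we delete letters from this run, none of them fresh, and obtain a run. The inserted letters force both $h+\Theta_j$ and $h-\Theta_j$ to be at least their old values at each boundary. So these values are unchanged, and the new subword is admissible. Its path is anchored, and its effect on $I$ is nonnegative throughout.

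The auxiliary alphabet and its effects do not depend on $k$. The vector $u$, extended by zeros on the fresh letters, has effect zero. Take $\varepsilon<1$ from Corollary 7 for $u$. For large $k$, the auxiliary run is $(u,\varepsilon)$-thin. By Lemma 14(4), we can delete a representative of $a_k\varepsilon u/2$, and no fresh letter is deleted. Therefore
$$u_k-\varepsilon u/2\in O_I(t_k).$$
This vector has norm $1-\varepsilon/2$. Its distance from $O_I$ is at least that of $u_k$, because $u$ lies in the convex cone $O_I$. So $1-1/k\le1-\varepsilon/2$, which is false for large $k$. ∎

**Claim B.** *Some $u_*\in O_Z$ has positive effect on every counter of $Z$.*

*Proof.* We have $\Delta_Z\ge0$ on $O_Z$. Let $W$ be the set of counters of $Z$ on which some element of $O_Z$ has positive effect, and let $I=Z\setminus W$. Then $\Delta_I$ vanishes on $O_Z$, and some element of $O_Z$ has positive effect on all of $W$. We must show that $I$ is empty.

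Let $u\in O_I$, and choose $u_*\in O_Z$ with effect greater than $B|u|$ on every counter of $W$. Given $t>0$, approximate $u$ by an element of $O_I(t)$, witnessed by a path $Q$. Choose $\delta\le t$ with $Q=cP$ on $[0,\delta]$. Approximate $u_*$ by an element of $O_Z(\delta)$, witnessed by a path $Q_*$ stopped at $\delta$.

The path $Q+Q_*$ is anchored and has nonnegative effect on $Z$ throughout $[0,t]$. Before $\delta$ this holds for each summand. After $\delta$, the effect of $Q_*$ dominates on $W$. It follows that $u+u_*\in O_Z$, and so $\Delta_Iu=0$.

Claim A now gives $P(t)\in O_I(t)\subseteq O_I$ for all small $t$. So the counters in $I$ vanish near $0$. By the definition of $Z$, the set $I$ is empty. ∎

By Claim A with $I=\emptyset$, fix $\eta_0>0$ with $O_\emptyset(\eta_0)\subseteq O_\emptyset$.

**Claim C.** *$P(b)\in O_Z$ for every $b\in(0,\eta_0]$.*

*Proof.* Take $u_*$ as in Claim B, scaled to be arbitrarily small. Cut $[0,b]$ into $n$ equal intervals, with $n$ so large that $Bb/n$ is smaller than each coordinate of $\Delta_Zu_*$. The increments $p_1,\dots,p_n$ of $P$ over these intervals belong to $O_\emptyset(\eta_0)$, hence to $O_\emptyset$.

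So each $p_j$ can be approximated by the final value of a path in $\mathcal C$ that stops arbitrarily early. Cutting off a short initial part, we may also assume that this path is zero near $0$.

Given $t>0$, choose such paths within $[0,t]$ for $p_n,p_{n-1},\dots,p_1$, each stopping before the previously chosen one starts. Finally choose an anchored path, with nonnegative effect on $Z$, that approximates $u_*$ and stops before all of them start.

The sum of these paths is anchored and ends arbitrarily near $u_*+P(b)$. During the $j$-th piece, its effect on each counter $i\in Z$ is at least
$$(\Delta u_*)_i+v_i((j-1)b/n)-Bb/n>0,$$
up to the approximation errors, which we can make arbitrarily small. Hence $u_*+P(b)\in O_Z$. Now let $u_*$ tend to zero. ∎

#### Step 3: exact removal

Let $b\le\eta_0$ with $v(b)\ne0$, and put $g=1-\lambda$. The idea is to create a reserve on $Z$ early, correct all errors while the reserve is present, and use it up by time $b$.

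Say that a function $R$ is *realizable* on $[s,t]$ if
$$\bigl(\Delta(P-R)(s),\ (P-R)(t)-(P-R)(s)\bigr)$$
is removable from $[s,t]$. This depends only on $R(s)$ and $R(t)$, and is preserved by concatenation. We need a realizable $R$ on $[0,b]$ with $R(0)=0$ and $R(b)=gP(b)$. By (P):

> **(P′)** $R$ is realizable on any interval on which $R=g'P+z'$, where $0<g'<1$ and $z'$ is a constant with $\Delta z'\ge0$ and $\Delta z'\ne0$.

Call a finite set $X$ of times *full* if $v$ is nonzero at each of its points and every counter of $Z$ is positive at one of them. Full sets exist arbitrarily near $0$. Put
$$P_X(t)=\frac1{|X|}\sum_{s\in X}P(\min(s,t)).$$

We make the following choices, in this order.

1. Choose a full set $X$ with maximum $b$, and put $p_*=P_X(b)$. Then $\Delta_Zp_*>0$, and $p_*\in O_Z$ by Claim C.

2. Choose $0<t_1<t_2<\min X$ and a finite partition of $[t_1,t_2]$ into intervals $I_l$ whose increments $z_l$ under $P$ satisfy $\sum_lE(z_l)=E$. This is possible by the definition of $E$. Apply Corollary 7 to $\Delta_Y$ and $z_l/|z_l|$, obtaining $\varepsilon_l$ and $\Gamma_l$. The union $\Gamma$ of the $\Gamma_l$ spans $E$, and $z=\sum z_l$ is a positive combination of $\Gamma$.

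3. Choose $\varepsilon>0$ such that $6B\varepsilon|z|$ is smaller than each coordinate of $\Delta_Zp_*$.

4. Choose an anchored path $Q$, stopped at $t_1$, with $\Delta_ZQ\ge0$ and $Q(t_1)=p_*+e$. Take $e\in E$ so small that $|e|<\varepsilon|z|$ and $\varepsilon z+e$ is a positive combination of $\Gamma$. Let $Q=cP$ on $[0,\delta]$, where $\delta<t_1$.

5. For small $\kappa>0$ put $g_0=g-\kappa+\kappa c$ and
$$R'(t)=(g-\kappa)P(t)+\kappa Q(t)+\kappa\varepsilon\int_0^t\mathbf 1_{[t_1,t_2]}\,dP .$$
Since $g<1$, we can choose $\kappa<g/2$ such that $R'\in\mathcal P$, $0<g_0<1$, and $3\kappa\varepsilon|z|<\varepsilon_l\,g|z_l|/2$ for all $l$.

6. Choose a full set $X_0$ with maximum $a<\delta$, and put $z_0=(1-g_0)P_{X_0}(a)$. Take $a$ so small that
$$f=\kappa(\varepsilon z+e)+z_0$$
is a positive combination of $\Gamma$ and $|f|<3\kappa\varepsilon|z|$.

Define
$$R=g_0P+(1-g_0)P_{X_0}\ \text{ on }[0,a],\qquad R=gP+\kappa(p_*-P_X)\ \text{ on }[t_2,b].$$
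Then $R(0)=0$ and $R(b)=gP(b)$. On $[0,\min X_0]$ we have $R=P$, so nothing needs to be removed. Statement (P′) applies between consecutive points of $X_0$, and between consecutive points of $\{t_2\}\cup X$. So $R$ is realizable on $[0,a]$ and on $[t_2,b]$.

It remains to treat $[a,t_2]$. Direct substitution gives
$$R(a)=R'(a)+z_0,\qquad R(t_2)=R'(t_2)+z_0-f.\tag{2}$$
Let $(r^*,q^*)$ be a representative of the pair to be removed. All the vectors in (2) lie in $E$. Hence $r^*$ vanishes on $Y$, and $\Theta q^*=0$.

Take an admissible subword with path $R'$, and perform its deletions in the cells contained in $[a,t_2]$. Let $q_0$ be the deleted Parikh vector.

We may assume that $q_0$ is divisible. Indeed, choose an unlimited $n$ with $(n!)^{|A|}H=o(L)$. Among any $(n!)^{|A|}$ integer vectors, some nonempty subfamily sums to zero modulo $n!$. So restoring fewer than $(n!)^{|A|}$ cells makes $q_0$ divisible by $n!$, and this does not change the path.

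By (2), the vector $q^*-q_0$ is divisible, lies in $\ker\Theta$, and satisfies $\operatorname{st}((q^*-q_0)/L)=f$. By Lemma 14(4), it is an $\mathbb N$-combination of $\Gamma$.

The part of our subword in $I_l$ is thin on $Y$, has direction $z_l/|z_l|$, and has length at least $g|z_l|L/2$. By choice 5 and Corollary 7, we can delete from it the terms of the combination that belong to $\Gamma_l$. We have now deleted exactly $q^*$, and the counters in $Y$ remain nonnegative.

Finally consider the counters in $Z$, with the source lowered by $r^*$. Before the last round of deletions, their values at scale $L$ are $\Delta_Z(R'+z_0)$. On $[a,t_1]$ these are at least $\Delta_Zz_0>0$. On $[t_1,t_2]$, each coordinate $i\in Z$ is at least
$$\kappa\bigl((\Delta p_*)_i-2B\varepsilon|z|\bigr)>4B\kappa\varepsilon|z|>B|f|.$$
The last deletions take place in $[t_1,t_2]$ and change these values by at most $B|f|$. So the counters in $Z$ remain positive.

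Hence $R$ is realizable on $[a,t_2]$. This proves Lemma 16 and Theorem 15. ∎

## 5. Proofs of the main results

**Proof of Theorem 1.** Suppose no constant works. For each $C$ take a counterexample, and replace it by a shortest subword that is a run from the same source with the same values of $\Delta$ and $\Phi$. These values are not both zero, since otherwise the empty word would do.

By transfer, there is a nonstandard run $(x,w)$ of unlimited length $L$ that cannot be shortened in this way and satisfies $|\Delta w|+|\Phi w|=o(L)$. Its direction $p$ satisfies $\Delta p=0$ and $\Phi p=0$.

A counter whose initial value is an unlimited multiple of $L$ stays nonnegative along every subword. Apply Theorem 15 to the other counters, with $\lambda=1/2$. By monotonicity, $(0,p/2)$ is removable. A representative $q^*$ of $p/2$ is nonzero and satisfies $\Delta q^*=0$ and $\Phi q^*=0$ exactly. Deleting it shortens the run, a contradiction. ∎

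**Proof of Corollary 2.** Add a counter for each state and each transition, and place one token on the current state. Encode a transition by two letters. The first moves the token from the source state to the transition's counter and performs the update. The second moves the token to the target state.

Use separate copies of the first letters for marked steps, and let $\Phi$ count these copies. Apply Theorem 1. The surviving first letters form the required run. ∎

**Proof of Corollary 3.** By Corollary 2, it suffices to search runs whose counters are $O(1+|x|+|y|)$. Guess such a run one configuration at a time. This takes linear space for binary input and logarithmic space for unary input. ∎

**Proof of Corollary 4.** For part 1, mark the visible steps and apply Corollary 2. The counters then fit in $O(\log n)$ bits.

For part 2, view a matrix grammar as a context-free grammar whose sequence of rules is controlled by a finite automaton. Fix a derivation of a word of length $n$. Call an occurrence of a nonterminal *live* if it yields a nonempty word, and *dead* otherwise. At most $2n$ steps produce a terminal or at least two live occurrences. These steps cut the derivation into phases. In each phase, at most $n$ live occurrences change their symbols and emit dead ones.

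Simulate the derivation in a VASS whose states are those of the control automaton. It has a counter for the dead occurrences of each nonterminal. It also has a counter for each pair $(X,X')$, counting the live occurrences that carry $X$ now and must carry $X'$ at the end of the phase. Load these tokens one at a time at the start of each phase, and unload them from the counters $(X',X')$ at its end. This VASS depends only on the grammar.

Mark the loads, the unloads and the steps separating the phases. There are $O(n^2)$ of them, so Corollary 2 gives a run of length $O(n^2)$ that retains them all. Unmarked steps preserve the number of live tokens with each second component. So every live occurrence still carries its prescribed symbol at the end of each phase, and the shorter run describes a derivation of the same word.

This gives membership in NP. Storing the terminals and live occurrences explicitly, and counting the dead occurrences in binary, gives a nondeterministic linear-space algorithm. So the language is context-sensitive. ∎

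Whether a valid constant $C$ can be computed from the VASS remains open.
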